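\documentclass[12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\sys}{\operatorname{sys}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Weak mixing on curves]{Weak mixing of interval exchange transformations on curves}
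\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the weak mixing theorem of Avila and Forni is inherited by curves of interval exchange transformations. Fix an irreducible permutation which is not a rotation. On any $C^2$ curve of length vectors, almost every point which satisfies the positivity condition of Minsky and Weiss, and whose coordinates are linearly independent over the algebraic numbers, is weakly mixing. In particular, the exchange which reverses the order of $d\geq3$ intervals of lengths $s,s^2,\dots,s^d$ is weakly mixing for almost every $s>0$. The proof combines nondivergence estimates in strata of translation surfaces with a H\"older estimate for eigenvalues.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about interval exchange transformations whose lengths depend on a single parameter. Let $\sigma$ be a permutation of $\{1,\dots,d\}$ and let $\ba\in\R^d_+$. Cut $I=[0,\sum a_i)$ into consecutive intervals $I_1,\dots,I_d$ of lengths $a_1,\dots,a_d$, and translate them so that $I_i$ comes in position $\sigma(i)$. The resulting map $T_\ba:I\to I$ preserves Lebesgue measure. Write $e(\theta)=e^{2\pi i\theta}$. The map $T_\ba$ is \emph{weakly mixing} if every measurable solution $\psi$ of
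$$\psi\circ T_\ba=e(\theta)\psi,\qquad \theta\in\R,$$
is almost everywhere constant. The permutation is \emph{irreducible} if it preserves no set $\{1,\dots,k\}$ with $k<d$, and is a \emph{rotation} if $\sigma(i+1)\equiv\sigma(i)+1 \pmod d$ for all $i<d$.

For irreducible $\sigma$ which is not a rotation, Avila and Forni \cite{AF} proved that $T_\ba$ is weakly mixing for almost every $\ba$. We ask whether this remains true when $\ba$ is confined to a curve. The model case is Mahler's curve
\begin{equation}\label{mahler}
\ba(s)=(s,s^2,\dots,s^d),\qquad s>0.
\end{equation}
Our results are as follows.
\begin{enumerate}
\item We prove almost sure weak mixing on curves under the hypothesis which Minsky and Weiss \cite{MW} use for unique ergodicity, together with a linear independence condition. This is Theorem \ref{thm:main}.
\item We answer the weak mixing form of Mahler's question, for the curve (\ref{mahler}) and the order reversing permutation, in every dimension.
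\item We obtain a statement for submanifolds of any dimension, which contains the theorem of Avila and Forni for interval exchanges.
\end{enumerate}
We first describe what was known.

\subsection{Interval exchanges on manifolds}
Mahler conjectured that almost every point of (\ref{mahler}) has the same Diophantine exponent as a typical point of $\R^d$. This was proved by Sprind\v{z}uk \cite{Sp}, and was extended to nondegenerate manifolds by Kleinbock and Margulis \cite{KM} by means of quantitative nondivergence. Minsky and Weiss \cite{MW} proposed the analogous problem for interval exchanges: which curves inherit the dynamical properties of a typical $T_\ba$? They treated unique ergodicity, which is typical by Masur \cite{Ma1} and Veech \cite{V1}. They characterized the tangent lines which lift to horocycles, and deduced that almost every point of (\ref{mahler}) is uniquely ergodic when $\sigma(i)=d+1-i$.

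Typical weak mixing was proved by Katok and Stepin \cite{KS} for three intervals, and by Veech \cite{V2} for a class of permutations which contains the order reversing one for odd $d$. For that class weak mixing follows from a recurrence condition, see \cite{BN}. For the remaining permutations, the proof in \cite{AF} excludes parameters by varying all the lengths independently. Avila and Leguil \cite{AL} showed that the exceptional set does not have full Hausdorff dimension, but this does not prevent it from containing a given curve.

Two special kinds of one parameter family have been studied. Boshernitzan \cite{Bo} treated the maps induced by a fixed exchange on a varying interval. For the directional flows on a fixed translation surface, weak mixing in almost every direction was proved by Avila and Delecroix \cite{AD} for non-arithmetic Veech surfaces, and by Arana-Herrera, Chaika and Forni \cite{ACF} for all surfaces without a circle factor. These families of flows lie in one $\mathrm{SL}_2(\R)$-orbit, where the genericity theorems of Chaika and Eskin \cite{CE} are available. A curve such as (\ref{mahler}) does not lie in one orbit; the resulting difficulty is discussed in \cite{FSU}. To our knowledge, weak mixing on (\ref{mahler}) for the order reversing permutation was not known for any even $d\geq4$.

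\subsection{Main Results}
Let $Q$ be Veech's alternating form
$$Q(\ba,\bb)=\sum_{i<j,\ \sigma(i)>\sigma(j)}(a_jb_i-a_ib_j).$$
Given a curve $s\mapsto\ba(s)\in\R^d_+$ we write $T_s=T_{\ba(s)}$, and for a measure $\mu$ on $I$ we put $\vec\mu=(\mu(I_1),\dots,\mu(I_d))$. We will use one condition on $\sigma$ and two on the parameter $s$.
\begin{enumerate}
\item[(A1)] The permutation $\sigma$ is irreducible and is not a rotation.
\item[(A2)] The coordinates of $\ba(s)$ are linearly independent over $\overline\Q\cap\R$.
\item[(A3)] We have $Q(\vec\mu,\ba'(s))\neq0$ for every $T_s$-invariant Borel probability measure $\mu$.
\end{enumerate}
In the presence of (A2), condition (A3) is the positivity condition of \cite{MW}. It holds if $Q(\be_i,\ba'(s))>0$ for every standard basis vector $\be_i$. It also holds if $T_s$ is uniquely ergodic and $Q(\ba(s),\ba'(s))\ne0$.

\begin{theorem}\label{thm:main}
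Assume (A1) and let $\ba$ be a $C^2$ curve in $\R^d_+$. Then $T_s$ is weakly mixing for almost every $s$ which satisfies (A2) and (A3).
\end{theorem}

\begin{corollary}\label{cor:mahler}
Let $d\geq3$ and $\sigma(i)=d+1-i$. Then the exchange with lengths $(s,s^2,\dots,s^d)$ is weakly mixing for almost every $s>0$.
\end{corollary}

\noindent Indeed, (A2) holds for transcendental $s$, almost every $T_s$ is uniquely ergodic by \cite[Theorem 1.3]{MW}, and $Q(\ba,\ba')=\sum_{i<j}(i-j)s^{i+j-1}<0$.

\begin{corollary}\label{cor:manifold}
Assume (A1). Let $X\subset\R^d_+$ be a connected analytic submanifold which lies in no linear hyperplane defined over $\overline\Q$, and on which the form $Q(\ba,d\ba)$ does not vanish identically. Then almost every uniquely ergodic point of $X$ is weakly mixing.
\end{corollary}

\noindent Outside a null set, $X$ is locally foliated by curves with $Q(\ba,\ba')\neq0$, and its points have independent coordinates. So this follows from Theorem \ref{thm:main} and Fubini's theorem.

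\subsection{Remarks}
\begin{enumerate}
\item No curvature is required, so Theorem \ref{thm:main} applies to lines as well. Condition (A2) cannot simply be dropped: shearing a square-tiled surface with one horizontal cylinder gives a segment of exchanges which satisfy (A3) and have rotations as factors.
\item We say nothing about curves on which $Q(\ba,\ba')$ vanishes identically.
\item The proof has two cases, according as the endpoints of $I$ are distinct or equal on the suspension surface. The first case is Veech's argument \cite{V2} combined with the recurrence argument of \cite{MW}. The second case, which includes Corollary \ref{cor:mahler} for even $d$, is the new one.
\item As in \cite{V2,AF}, an eigenvalue produces a cohomology class which stays close to the integer lattice under renormalization. The difficulty is that the nearest lattice point may change during excursions to the cusp. We do not count these changes. We show instead that nearby parameters share the same lattice point (Lemma \ref{holder}), and that with probability at least $1/2$ the class grows to a definite size before the lattice point can change (Lemmas \ref{track} and \ref{passage}). Rigidity arguments for eigenvalues along a family are also used in \cite{ACF}.
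\item The lifting of tangent lines to horocycles comes from \cite{MW}. Expansion of cohomology classes rests on \cite{Fo,EM,EMM}, and our use of Margulis functions follows \cite{At,CE}.
\end{enumerate}

\section{The weak mixing theorem: general setup}

\subsection{Translation surfaces}
Let $S$ be a closed oriented surface and $\Sigma\subset S$ a finite nonempty set. Let $\widetilde\cH$ be a stratum of marked translation structures of any area on $(S,\Sigma)$, with period map
$$\hol z=\Re z+i\Im z\in H^1(S,\Sigma;\bbC).$$
We write $\cH$ for a connected component of the unmarked stratum of area one, and say that a marked surface lies in $K\subset\cH$ if its image does. The group $G=\mathrm{SL}_2(\R)$ acts on both spaces, and we put
$$g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad u_r=\begin{pmatrix}1&r\\0&1\end{pmatrix}.$$
Let $\sys(z)$ be the length of the shortest saddle connection, and let
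$$\|v\|_z=\sup_\gamma\frac{|v(\gamma)|}{|\hol z(\gamma)|},$$
the supremum being over saddle connections. We use the following standard facts, see \cite[\S2.2]{AGY} and \cite[\S5]{AG}.
\begin{enumerate}
\item[(N1)] These norms define a complete metric $\dist$ on $\widetilde\cH$. Along a path of length $\ell$, both $\sys$ and the norm of a fixed class change by a factor at most $e^\ell$. Hence, if $\|v\|_z<1$, the straight path $z+rv$, $0\le r\le1$, exists and has length at most $-\log(1-\|v\|_z)$. Its endpoint depends continuously on $(z,v)$.
\item[(N2)] We have $\|v\|_{gz}\le\|g\|\,\|v\|_z$. Thus $e^t\|v\|_{g_tz}$ is nondecreasing and $e^{-t}\|v\|_{g_tz}$ is nonincreasing in $t$.
\item[(N3)] Give $H^1(S;\R)$ the quotient norm, also denoted $\|\cdot\|_z$. Then $|v(\gamma)|\le\|v\|_z\operatorname{length}_z(\gamma)$ for closed curves $\gamma$. In area one, $\sys(z)\ll1$ and the diameter of $z$ is $\ll1/\sys(z)$.
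\end{enumerate}
The intersection form is normalized so that $\langle\Re z,\Im z\rangle$ is the area. For $z$ of area one, the \emph{balanced part} of $v\in H^1(S;\R)$ is the absolute class
$$\pi_zv=v-\langle v,\Im z\rangle\Re z-\langle\Re z,v\rangle\Im z,$$
and $v$ is \emph{balanced} if $\pi_zv=v$. Note that $\pi_{gz}=\pi_z$.

\subsection{Lifting the curve}
We recall Masur's suspension \cite{Ma1}. Let $\tau$ be a positive multiple of the vector $(\sigma(j)-j)_j$. Form the polygon whose upper boundary has the edges $a_j+i\tau_j$ in the order $1,\dots,d$, and whose lower boundary has the same edges in the order $\sigma^{-1}(1),\dots,\sigma^{-1}(d)$. By irreducibility, $I$ is a horizontal diagonal. Gluing corresponding edges gives a translation surface $x(\ba)$ on which $T_\ba$ is the first return map of the vertical flow to $I$. Evaluation on the edges identifies cohomology relative to the vertices with $\R^d$, and the intersection form with $Q$. The class $\bb$ takes the value $Q(\be_j,\bb)$ on the loop which flows from $I_j$ back to $I$ and then closes up along $I$.

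If the endpoints of $I$ coincide on $S$ and the genus is one, then $I$ is a closed geodesic on a flat torus and $\sigma$ is a rotation. So under (A1), either the endpoints are distinct, or the genus is at least two. Let $\Sigma$ consist of the zeros, together with the endpoints of $I$ if they are distinct. We use the same letter for a vector and for its image under the rational surjection $\R^d\to H^1(S,\Sigma;\R)$. Let $\iota\in H^1(S\setminus\Sigma;\Z)$ be the intersection number with $I$. It equals $\pm1$ on the loops just described, so it is primitive.

\begin{definition}
Let $\chi$ be a unitary character of $H_1(S\setminus\Sigma;\Z)$. A \emph{$\chi$-eigenfunction} on a translation surface is a measurable function $F$ of modulus one on the universal cover of $S\setminus\Sigma$, constant along vertical leaves, with $F\circ\gamma=\chi(\gamma)F$ for all deck transformations $\gamma$.
\end{definition}

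An eigenfunction of $T_\ba$ of modulus one and eigenvalue $e(\theta)$ gives an $e(\theta\iota)$-eigenfunction on $x(\ba)$, for the appropriate choice of sign of $\iota$. To see this, extend it vertically from $I$ up to the next return, lift it to the cover, and correct by the factor $e(-\theta)$ at each upward crossing of $I$.

The next lemma is a form of \cite[Theorem 1.1]{MW}. We give a proof which allows marked points.

\begin{lemma}\label{lift}
Let $s_0$ satisfy (A2) and (A3). After a $C^2$ change of parameter, there is a continuous curve $y(s)\in\widetilde\cH$ of area one, defined near $s_0$, with
$$\hol y(s)=\ba(s)+i\ba'(s),$$
such that $y(s)$ has a $\chi$-eigenfunction whenever $x(\ba(s))$ does.
\end{lemma}

\begin{proof}
By (A3) we can reparametrize so that $Q(\ba,\ba')=1$ near $s_0$. By convexity, $Q(\vec\mu,\ba'(s_0))>0$ for all invariant probability measures $\mu$ of $T_{s_0}$. By (A2), the surface $x=x(\ba(s_0))$ has no vertical saddle connection, so $T_{s_0}$ is minimal and has finitely many ergodic measures. Also $Q(\vec\mu,\tau)>0$, since it is the mean return time. Taking $\tau$ large and putting $\beta=\ba'(s_0)-\tau$, we therefore have, for some $\varepsilon>0$ and all $\mu$,
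\begin{equation}\label{ratio}
|Q(\vec\mu,\beta)|\le(1-2\varepsilon)Q(\vec\mu,\tau).
\end{equation}
We claim that there is $C$ such that every saddle connection $\gamma$ of $x$ satisfies
$$|\beta(\gamma)|\le(1-\varepsilon)|\Im x(\gamma)|+C|\Re x(\gamma)|.$$
Otherwise let $\gamma_j$ violate this with $C=j$. The directions of the $\gamma_j$ tend to the vertical, so their lengths tend to infinity. Along a subsequence, normalized arc length on $\gamma_j$ converges on $S\setminus\Sigma$ to a measure of mass at most one which is invariant under the vertical flow. Represent $\beta$ by a closed form vanishing near $\Sigma$. Then (\ref{ratio}) gives $\limsup|\beta(\gamma_j)|/\operatorname{length}(\gamma_j)\le1-2\varepsilon$, a contradiction.

The claim gives $\|e^{-t}\beta\|_{g_tx}\le1-\varepsilon+Ce^{-2t}<1$ for some fixed large $t$. By (N1), for $s$ near $s_0$ we can define
$$y(s)=g_{-t}\big(g_tx(\ba(s))+ie^{-t}(\ba'(s)-\tau)\big).$$
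Only imaginary parts of periods change along the straight path used here. The piecewise affine maps between nearby surfaces on the path thus preserve vertical leaves, their transverse measure and null sets. They carry eigenfunctions to eigenfunctions.
\end{proof}

Countably many such neighbourhoods cover the parameters in Theorem \ref{thm:main}. So we fix a small compact interval $J$ inside the domain of $y$, and let $J_0\subset J$ be the set where (A2) holds. It suffices to show that $T_s$ is weakly mixing for almost every $s\in J_0$. Put $y_t(s)=g_ty(s)$, and call $t$ a \emph{$K$-time} of $s$ if $y_t(s)\in K$.

The periods of $y(s+h)$ and $u_hy(s)$ differ by $O(h^2)+iO(|h|)$. Applying (N2) along the segment joining these surfaces in a fixed chart gives
\begin{equation}\label{shadow0}
\dist\big(y_t(s+h),g_tu_hy(s)\big)\ll e^{2t}h^2+|h|\qquad(t\geq0).
\end{equation}
In particular, for large $t$,
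\begin{equation}\label{shadow}
\dist\big(y_{t+\ell}(s+re^{-2t}),\,g_\ell u_ry_t(s)\big)\ll e^{-t}\qquad(0\le r\le1,\ 0\le\ell\le t/2).
\end{equation}

\subsection{Some auxiliary lemmas}
For an upward vertical segment $\alpha$ on $z$, let $\overline\alpha$ be the loop obtained by joining its endpoints by a shortest path.

\begin{definition}
A class $w\in H^1(S;\R)$ is \emph{$\varepsilon$-tame} at $z$ if $\|w\|_z<\varepsilon$ and, for every $\lambda>0$, there is a vertical segment $\alpha$ on $z$ of length $\lambda$ with $\dist(w(\overline\alpha),\Z)<\varepsilon$.
\end{definition}

The following is Veech's criterion \cite{V2}, with an additional conclusion about long segments.

\begin{lemma}\label{veech}
Suppose that $y$ has a $\chi$-eigenfunction $F$, and that $g_ty$ lies in a compact set $K\subset\cH$ for an unbounded set of $t>0$. Then $\chi$ is trivial on small loops around the points of $\Sigma$. Moreover, for every $\varepsilon>0$ and all large $t$ with $g_ty\in K$, there is a class $w$, $\varepsilon$-tame at $g_ty$, with $e(w)=\chi$.
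\end{lemma}

\begin{proof}
It suffices to consider a sequence $t_j\to\infty$ with $g_{t_j}y\to z$ in $\cH$. Let $\Phi_j:z\to g_{t_j}y$ be piecewise affine homeomorphisms whose derivatives tend to the identity, and lift them to the universal covers.

Write $p+h$ for horizontal translation on $y$. The function $|F(p+h)-F(p)|$ descends to $S$, and its integral tends to $0$ with $h$. Horizontal translation by $h$ on $g_{t_j}y$ is translation by $e^{-t_j}h$ on $y$, and $F$ is constant vertically. Hence on any embedded square of fixed size in $g_{t_j}y$, the function $F$ is within $o(1)$ of a constant in $L^1$. Using chains of overlapping squares, we find constants $c_j$ of modulus one such that $c_jF\circ\Phi_j\to1$ in $L^1_{\mathrm{loc}}$. Therefore $\chi(\Phi_j\gamma)\to1$ for every loop $\gamma$. This proves the first assertion, and gives $w_j\in H^1(S;\R)$ with $e(w_j)=\chi$ and $\|w_j\|_{g_{t_j}y}\to0$.

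Fix a compact set $D$ in the universal cover of $z\setminus\Sigma$ whose image has area more than $0.9$. For large $j$, all points of $g_{t_j}y$ outside a set of area $0.2$ have a lift in $\Phi_j(D)$ at which $c_jF=1+o(1)$. The vertical flow preserves area, so for every $\lambda$ some vertical segment $\alpha$ of length $\lambda$ has two such endpoints. Close it up by projecting a path of bounded length between the two lifts. On the resulting loop $\chi=1+o(1)$. This loop differs from $\overline\alpha$ by a loop of bounded length, so $\dist(w_j(\overline\alpha),\Z)=o(1)$, uniformly in $\lambda$.
\end{proof}

The next lemma says that a tame class stays small, even through the cusp, for as long as its balanced part does. The telescoping in the proof is the usual one for deviations of ergodic integrals, compare \cite{Fo}.

\begin{lemma}\label{track}
For every compact $K\subset\cH$ there is $C$ with the following property. Let $w$ be $\varepsilon$-tame at $z\in K$, let $\ell\geq0$, and put
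$$\Delta=\int_0^{\ell+1}\frac{\|\pi_zw\|_{g_tz}}{\sys(g_tz)}\,dt.$$
If $\varepsilon+\Delta<1/C$, then $\|w\|_{g_\ell z}\le C(\varepsilon+\Delta)$.
\end{lemma}

\begin{proof}
Write $w=p\Im z+q\Re z+c$ with $c=\pi_zw$ and $|p|,|q|\ll\varepsilon$. Let $\alpha$ be a vertical segment on $z$ of length $\lambda\le e^\ell$. For $0\le k\le\lceil\ell\rceil$, let $\alpha_k$ be obtained by closing it with a shortest path on $g_kz$, with $\alpha_0=\overline\alpha$. By (N3), $\alpha_{k+1}-\alpha_k$ is represented on $g_kz$ by a loop of length $\ll1/\sys(g_kz)$. For $k=\lceil\ell\rceil$ the same is true of $\alpha_k$ itself. Summing over $k$ gives $|c(\overline\alpha)|\ll\Delta$, and so
$$w(\overline\alpha)=p\lambda+O(\varepsilon+\Delta).$$
By tameness, $\dist(p\lambda,\Z)\ll\varepsilon+\Delta$ for every $\lambda\in(0,e^\ell]$. If $\varepsilon+\Delta$ is small, continuity in $\lambda$ forces $|p|e^\ell\ll\varepsilon+\Delta$. The lemma follows, since $\|\Im z\|_{g_\ell z}\le e^\ell$, $\|\Re z\|_{g_\ell z}\le1$ and $\|c\|_{g_\ell z}\ll\Delta$.
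\end{proof}

We now compare eigenvalues at different parameters. Here each $T_s$ is rescaled to act on $[0,1)$.

\begin{lemma}\label{holder}
There is $C$ such that the following holds for every $0<\varepsilon<1/10$ and every Lipschitz function $\varphi$. Let $\psi,\psi'$ be eigenfunctions of $T_s,T_{s'}$ of modulus one, with eigenvalues $e(\theta),e(\theta')$, where $s,s'\in J$. Suppose that both are within $\varepsilon$ of $\varphi$ in $L^1$. If $|s-s'|>0$ is small enough in terms of $\varepsilon$ and $\varphi$, then
$$\dist(\theta-\theta',\Z)\le C\varepsilon|s-s'|^{1/2}.$$
\end{lemma}

\begin{proof}
Put $h=|s-s'|$. The division points and the translation lengths of the two maps differ by at most $C_1h$. Suppose that $x,T_sx,\dots,T_s^{k-1}x$ are all at distance more than $C_1kh$ from the division points of $T_s$. Then, by induction, the two orbits of $x$ have the same itinerary and $|T_s^kx-T_{s'}^kx|\le C_1kh$. The set $X_k$ of such $x$ has measure at least $1-2C_1dk^2h$, which is at least $1/2$ for $k\le k_0=\lfloor(4C_1dh)^{-1/2}\rfloor$. For these $k$,
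\begin{align*}
\tfrac12|e(k\theta)-e(k\theta')|&\le\int_{X_k}|\psi\circ T_s^k-\psi'\circ T_{s'}^k|+\|\psi-\psi'\|_1\\
&\le4\varepsilon+C_1kh\operatorname{Lip}(\varphi)\le5\varepsilon
\end{align*}
if $h$ is small. So $\dist(k(\theta-\theta'),\Z)\le5\varepsilon/2<1/4$ for all $k\le k_0$. This implies $\dist(\theta-\theta',\Z)\le5\varepsilon/(2k_0)$.
\end{proof}

\section{Proof of the main theorem when the endpoints are distinct}

We recall the quantitative nondivergence theorem for horocycles.

\begin{theorem}[{\cite[Theorem 6.3]{MW0}}]\label{nondiv}
There are $C,\alpha,\rho_0>0$ with the following property. Let $z\in\cH$, let $B$ be an interval and let $0<\rho\le\rho_0$. Suppose that every saddle connection has length at least $\rho$ on $u_rz$ for some $r\in B$. Then for all $\varepsilon>0$,
$$|\{r\in B:\sys(u_rz)<\varepsilon\}|\le C(\varepsilon/\rho)^\alpha|B|.$$
\end{theorem}

\begin{lemma}\label{recur}
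For almost every $s\in J$, the trajectory $y_t(s)$ returns to some compact subset of $\cH$ at arbitrarily large times.
\end{lemma}

\begin{proof}
We argue as in \cite{MW}. Cover $J$ by adjacent intervals $[s,s+e^{-t}]$. By (\ref{shadow0}), on each of them $y_t(s+h)$ is at bounded distance from the horocycle $g_tu_hy(s)$. A saddle connection of $y(s)$ with holonomy $(\xi,\zeta)$ satisfies
$$\max_{0\le h\le e^{-t}}e^t|\xi+h\zeta|\geq\max(|\xi|,|\zeta|/2)\gg1.$$
Theorem \ref{nondiv} and (N1) give $|\{s\in J:\sys(y_t(s))<\varepsilon\}|\ll\varepsilon^\alpha$, uniformly in large $t$. By Fatou's lemma, $\sys(y_t(s))\to0$ only on a null set.
\end{proof}

By Masur's criterion \cite{Ma2}, recurrence implies unique ergodicity. So for almost every $s\in J$, if $T_s$ is not weakly mixing, then it has an eigenfunction $\psi_s$ of modulus one with eigenvalue $e(\theta_s)\neq1$. The surface $y(s)$ then has an $e(\theta_s\iota)$-eigenfunction.

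Suppose that the endpoints of $I$ are distinct. Then $\iota=\pm1$ on a small loop around one of them, and Lemma \ref{veech} gives $e(\theta_s)=1$. This contradiction proves Theorem \ref{thm:main} in this case.

\section{Margulis functions}

From now on the endpoints of $I$ coincide. Thus the genus is at least two, $\Sigma$ is the set of zeros, and $\iota\in H^1(S;\Z)$. By an \emph{invariant set} we mean a closed $G$-invariant proper subset of $\cH$, possibly empty. We write $|v|_z$ for the Hodge norm on $H^1(S;\R)$. It is comparable to $\|v\|_z$ over compact subsets of $\cH$. We will use the following results.

\begin{theorem}[{\cite[Theorems 2.2, 2.11, Proposition 2.13]{EMM}, \cite{Wr}}]\label{emm}\
\begin{enumerate}
\item In period coordinates, the cone over an invariant set is locally a finite union of subspaces $V\otimes\bbC$, where $V\subsetneq H^1(S,\Sigma;\R)$ is defined over a real number field.
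\item For every invariant set $M$ there are $f=f_M:\cH\setminus M\to[1,\infty)$ and $b>0$ with the following properties. The function $f$ is bounded on compact sets, and its sublevel sets are relatively compact in $\cH\setminus M$. The ratio $f(gz)/f(z)$ is bounded for $g$ in any compact set. For every $c>0$ there is $t_0$ such that $\int_{\mathrm{SO}(2)}f(g_tkz)\,dk\le cf(z)+b$ for all $z$ and all $t\geq t_0$.
\item For $\phi\in C_c(\cH)$ and $\varepsilon>0$ there is an invariant set $M$ such that, for every compact $K\subset\cH\setminus M$, all sufficiently large $L$ and all $z\in K$, the average $\frac1L\int_0^L\int_0^1\phi(g_tu_rz)\,dr\,dt$ is within $\varepsilon$ of the mean of $\phi$ for the Masur--Veech measure.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[\S\S2--5]{Fo}, \cite[\S2]{FMZ}, \cite[Proposition 4.3]{AG}}]\label{forni}\
\begin{enumerate}
\item Give a Teichm\"uller disc the metric of curvature $-4$. For $0\neq v\in H^1(S;\R)$, the function $z\mapsto\log|v|_z$ has gradient of norm at most $1$. If $v$ is balanced, the norm of the gradient is bounded away from $1$, uniformly over compact subsets of $\cH$.
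\item The Laplacian of this function is at least $2\Lambda(z)$, where $\Lambda\geq0$ is a continuous function on $\cH$ which is not identically zero.
\item For every compact $K\subset\cH$ there is $T$ with the following property. Suppose that $z,g_tz\in K$ and that the trajectory between them spends time at least $T$ in $K$. Then $e^t\|v\|_{g_tz}\geq2\|v\|_z$ for all $v\in H^1(S,\Sigma;\R)$ with $\langle v,\Im z\rangle=0$.
\end{enumerate}
\end{theorem}

\noindent In (2), $\Lambda$ is the least eigenvalue of Forni's Hermitian form, and its zero set is the determinant locus.

Fix an invariant set $M$ and put $f=f_M$. Let $L\geq2$ be such that $B=e^{2L}$ is an integer, and set
$$P\phi(z)=\frac1B\sum_{j=0}^{B-1}\phi(g_Lu_{j/B}z).$$
If $r=\sum_{k\geq1}j_kB^{-k}$ is uniform in $[0,1]$, then $z_0=z$, $z_k=g_Lu_{j_k/B}z_{k-1}$ is a Markov chain with transition operator $P$, and
\begin{equation}\label{chain}
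g_{kL}u_rz\in u_{[0,1]}z_k.
\end{equation}
For $r\in[0,1]$, the matrix $u_r$ is a bounded lower triangular matrix times the rotation by $-\arctan r$. The triangular factor stays bounded under conjugation by $g_t$, $t\geq0$. So after enlarging $b\geq1$ and $t_0$, Theorem \ref{emm}(2) gives
\begin{equation}\label{marg}
\int_0^1f(g_tu_rz)\,dr\le\frac{f(z)}{10}+b,\qquad Pf\le\frac f{10}+b\qquad(t,L\geq t_0).
\end{equation}
In particular, if $f(z)>10b$ then some step of the chain divides $f$ by at least $5$. So the set $\{f\le10b\}$ can be reached from $z$ in $O(1+\log f(z))$ steps. At each step both norms and $\sys$ change by bounded factors. Hence there is $D\geq1$ with
\begin{equation}\label{compare}
\|v\|_z/\sys(z)\ll f(z)^D|v|_z\qquad(v\in H^1(S;\R)).
\end{equation}

\subsection{Frequent returns}
We say that $s$ \emph{returns frequently to $K$ with rate $c$} if its set of $K$-times has lower density at least $c$ and meets $[t,t+\sqrt t]$ for all large $t$.

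\begin{lemma}\label{frequent}
There are a compact $K\subset\cH\setminus M$ and $c>0$ such that the following holds for almost every $s\in J$. If $y_t(s)$ returns to some compact subset of $\cH\setminus M$ at arbitrarily large times, then $s$ returns frequently to $K$ with rate $c$.
\end{lemma}

\begin{proof}
Let $n_k$ be the number of $j<k$ with $f(z_j)\le10b$. By (\ref{marg}), the sequence $5^k(10b)^{-n_k}f(z_k)$ is a supermartingale. So for a small fixed $c_1>0$, the probability that $n_k\le c_1k$ is at most $2^{-k}f(z_0)$.

Let $K\subset\cH\setminus M$ be a compact neighbourhood of the closure of $g_{[0,1]}u_{[0,1]}\{f\le10b\}$, and let $K'\supset K$ be compact in $\cH\setminus M$. For a large integer $t$, cover $J$ by adjacent intervals $[s,s+e^{-2t}]$. If such an interval contains a parameter for which $t$ is a $K'$-time, then $f(y_t(s))\ll1$ by (\ref{shadow}). Start the chain at $y_t(s)$ and take $k=\lfloor\sqrt t/L\rfloor$. By (\ref{shadow}) and (\ref{chain}), all but a proportion $O(2^{-k})$ of the parameters in the interval have at least $c_1k$ integer $K$-times in $[t,t+\sqrt t]$.

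By the Borel--Cantelli lemma, for almost every $s$ this conclusion holds at all large integer $K'$-times $t$. Starting from one such time, we apply it repeatedly, each time at the last integer $K$-time found. It remains to replace $K$ by $g_{[0,1]}K$ and to let $K'$ exhaust $\cH\setminus M$.
\end{proof}

\subsection{Expanding functions}
\begin{definition}
Consider a family of positive functions $N$, each defined on a $G$-orbit of marked surfaces over $\cH\setminus M$ and satisfying $N(gz)\le\|g\|^2N(z)$. The family is \emph{expanding off $M$} if there are $C_0,c_0>0$, and for every large $L$ some $\delta_L\in(0,\infty]$, such that
\begin{equation}\label{expand}
\int_0^1\log N(g_Lu_rz)\,dr\geq\log N(z)-C_0+c_0L\,\mathbf 1_{\{f\le10b\}}(z)
\end{equation}
for all $N$ in the family and all $z$ with $N(z)<\delta_L$.
\end{definition}

The point of the next lemma is that $R$ depends neither on $\delta$ nor on the initial size of $N$.

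\begin{lemma}\label{passage}
Consider a family which is expanding off $M$, and fix a large $L$. For every compact $K\subset\cH\setminus M$ there is $R\geq3$ with the following property. Let $z\in K$ and $N(z)<\delta\le\delta_L$, with $\delta$ finite. Then for every $r$ in a subset of $[0,1]$ of measure at least $1/2$, there is $\ell\geq0$ such that
\begin{enumerate}
\item $\ell\le R\,(1+\log(\delta/N(z)))$;
\item $N(g_\ell u_rz)\geq\delta/R$ and $f(g_\ell u_rz)\le R$;
\item $N(g_tu_rz)\le R\delta$ for $0\le t\le\ell$, and $\int_0^{\ell+1}N(g_tu_rz)f(g_tu_rz)^D\,dt\le R\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{chain}), after increasing $C_0$ by an absolute constant we may replace the left side of (\ref{expand}) by $P\log N(z)$. Put $A=C_0+1$ and $U=\log N-A\log f$. By Jensen's inequality and (\ref{marg}), we have $P\log f\le\log f-\log5$ where $f>10b$, and $P\log f\le\log(2b)$ elsewhere. So if $L$ is large,
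$$PU\geq U+1\quad\text{wherever }N<\delta_L.$$
Dividing $N$ by $\delta$, we may assume $\delta=1$. Write $N_k,f_k,U_k$ for the values at $z_k$, and let $k_*$ be the first $k$ with $N_k\geq1$. Let $\Gamma$ bound the factor by which $N$ changes in one step. Since $U_k\le\log\Gamma$ for $k\le k_*$, optional stopping gives
\begin{equation}\label{time}
\mathbb E\,k_*\le\log\Gamma-U_0\ll1+\log(1/N_0).
\end{equation}
Choose $a\in(0,1/D]$ with $\Gamma^a\le2$, and put $X_k=e^{aU_k}=N_k^af_k^{-aA}$ and $Y_k=N_k^af_k$. For $k<k_*$, Jensen's inequality gives $\mathbb E(X_{k+1}\mid z_0,\dots,z_k)\geq e^aX_k$. Also $X_k\le2$ for $k\le k_*$. Summing the increments, we get
$$\mathbb E\sum_{k<k_*}X_k\le\frac2{e^a-1}.$$
Next, considering separately the cases $f_k\geq7b$ and $f_k<7b$,
$$\mathbb E(Y_{k+1}\mid z_0,\dots,z_k)\le2N_k^a\Big(\frac{f_k}{10}+b\Big)\le\frac{Y_k}2+2b(7b)^{aA}X_k.$$
Thus $S_m=\mathbb E\sum_{k\le\min(k_*,m)}Y_k$ satisfies $S_m\le Y_0+S_m/2+O(1)$, and so is bounded independently of $m$. By Markov's inequality and (\ref{time}), with probability at least $1/2$ we have both $k_*\ll1+\log(1/N_0)$ and
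$$\sum_{k\le k_*}N_kf_k^D\le\Big(\sum_{k\le k_*}Y_k\Big)^{1/a}\ll1.$$
As $N_{k_*}\geq1$, this also bounds $f_{k_*}$. Take $\ell=k_*L$ and use (\ref{chain}).
\end{proof}

We need two expanding families.

\begin{lemma}\label{hodge}
There is an invariant set $M_0$ such that the functions $z\mapsto|v|_z$, for $0\neq v\in H^1(S;\R)$, are expanding off $M_0$ with $\delta_L=\infty$.
\end{lemma}

\begin{proof}
In the coordinates $g_tu_rz$, the metric on the disc is $dt^2+\frac14e^{4t}dr^2$ and the Laplacian is $\partial_t^2+2\partial_t+4e^{-4t}\partial_r^2$. Put $m(t)=\int_0^1\log|v|_{g_tu_rz}\,dr$. By Theorem \ref{forni}(1), $|m'|\le1$ and $|\partial_r\log|v||\le e^{2t}/2$. Integrating Theorem \ref{forni}(2) in $r$ gives
$$m''+2m'\geq2\int_0^1\Lambda(g_tu_rz)\,dr-4e^{-2t}.$$
Integrating in $t$, we obtain
$$m(L)\geq\log|v|_z-3+\int_0^L\!\!\int_0^1\Lambda(g_tu_rz)\,dr\,dt.$$
Choose $\phi\in C_c(\cH)$ with $0\le\phi\le\Lambda$ and with mean $2c_0>0$. Let $M_0$ be given by Theorem \ref{emm}(3) with $\varepsilon=c_0$. Applying that statement to the closure of $\{f_{M_0}\le10b\}$ gives (\ref{expand}).
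\end{proof}

For a subspace $V\subset H^1(S,\Sigma;\R)$ put
$$N_V(z)=\min_{v\in V\otimes\bbC}\|\hol z-v\|_z,\qquad\nu_V(z)=\min_{v\in V}\|\Re z-v\|_z.$$
Then $\nu_V\le N_V$ and $N_V(gz)\le\|g\|^2N_V(z)$. By (N2), $\nu_V(g_tz)$ is nondecreasing in $t$.

\begin{lemma}\label{normal}
The functions $N_V$, on the orbits where they are positive, are expanding off every invariant set $M$.
\end{lemma}

\begin{proof}
In any normed space, $\int_0^1\log\|p+rq\|\,dr\geq\log(\|p\|+\|q\|)-O(1)$, as one sees by applying a norming functional of the larger vector. In the quotient by $V$ this gives
\begin{equation}\label{shear}
\int_0^1\log\nu_V(u_rz)\,dr\geq\log N_V(z)-O(1).
\end{equation}
By monotonicity of $\nu_V$, this proves (\ref{expand}) when $f(z)>10b$.

Let $f(z)\le10b$. By (\ref{marg}), for at least half of the $r\in[0,1]$ we have $f(g_tu_rz)\le8b$ for at least half of the $t\in[t_0,L]$. Fix such an $r$, and put $z'=u_rz$. There is $t\le L$ such that $z'$ and $z''=g_tz'$ lie in a compact set independent of $L$, in which the trajectory between them spends time at least $(L-t_0)/2$.

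Choose $v\equiv\Re z''\pmod V$ with $\|v\|_{z''}=\nu_V(z'')$. Write $v=v_1+\alpha\Re z''$ with $\langle v_1,\Im z''\rangle=0$. Then $|\alpha|,\|v_1\|_{z''}\ll\nu_V(z'')\ll e^{2L}N_V(z)$, so $|\alpha|\le1/2$ if $\delta_L$ is small. Now $(1-\alpha)\Re z'\equiv e^{-t}v_1\pmod V$. Iterating Theorem \ref{forni}(3), we get for some $c>0$
$$\nu_V(z')\le2e^{-t}\|v_1\|_{z'}\ll e^{-cL}\|v_1\|_{z''}\ll e^{-cL}\nu_V(z'')\le e^{-cL}N_V(g_Lu_rz).$$
For the other $r$ we use $\nu_V(z')\le N_V(g_Lu_rz)$. Together with (\ref{shear}), this proves (\ref{expand}).
\end{proof}

\section{Proof of the main theorem when the endpoints coincide}

\subsection{Avoiding invariant sets}
\begin{proposition}\label{avoid}
For every invariant set $M$ there are a compact $K\subset\cH\setminus M$ and $c>0$ such that almost every $s\in J_0$ returns frequently to $K$ with rate $c$.
\end{proposition}

\begin{proof}
For empty $M$ this follows from Lemmas \ref{recur} and \ref{frequent}. We use induction on $\dim M$.

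Let $\widetilde M\subset\widetilde\cH$ be the preimage of the cone over $M$. By Theorem \ref{emm}(1) and analytic continuation, $\widetilde M$ is a locally finite union of \emph{sheets}, none contained in another. Each sheet is a connected component $W$ of $\hol^{-1}(V\otimes\bbC)$, for a proper subspace $V$ defined over $\overline\Q$, and is $G$-invariant. The points lying on two sheets define an invariant set $M'$ of smaller dimension. Let $K'$ be the compact set which the inductive hypothesis provides for $M'$.

\medskip
\noindent\textbf{Claim 1.} \emph{We have $N_V(z)\le e^{\dist(z,W)}-1$. If $z$ is joined to $W$ by a path along which $N_V<1/2$, then $N_V(z)/2\le\dist(z,W)\le2N_V(z)$.}
\medskip

The first assertion, and with it the lower bound, follows from (N1). If $N_V(z)<1/2$, the points $z+v$ with $\|v\|_z<1/2$ and $\hol z+v\in V\otimes\bbC$ form a nonempty connected set. The component of $\hol^{-1}(V\otimes\bbC)$ containing it is locally constant in $z$, so it is $W$ all along the path. Now (N1) gives the upper bound.

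\medskip
Apply Lemmas \ref{normal} and \ref{passage} to $M'$ and $K'$, obtaining $L$ and $R$. Let $K''\subset\cH\setminus M'$ be a compact set containing $K'$ and $\{f_{M'}\le R\}$. Choose $\delta<\min(\delta_L,1/(2R))$ so that no point over $K''$ is within $2R\delta$ of two sheets. Let $K_*\subset\cH\setminus M$ be a compact neighbourhood of
$$\{z\in K'':\dist(z,\widetilde M)\geq\delta/(2R)\}.$$
For $T\in\N$, let $E_T$ be the set of $s\in J_0$ which return frequently to $K'$ and have no $K_*$-time $t\geq T$. By Lemma \ref{frequent}, it suffices to show that $E_T$ is null.

Let $s\in E_T$. At every $K'$-time $t\geq T$, the surface $y_t(s)$ is within $\delta/(2R)$ of a unique sheet $W_t$. Its subspace $V_t$ satisfies $N_{V_t}(y_t(s))<\delta$. Put $\kappa=1/(4R)$.

\medskip
\noindent\textbf{Claim 2.} \emph{There are arbitrarily large $K'$-times $t$ with $N_{V_t}(y_t(s))\geq e^{-\kappa t}$.}
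\medskip

Suppose not. For large $K'$-times $t<t'\le t+2\sqrt t$, Claim 1 and (N2) give
$$\dist(y_{t'}(s),W_t)\le2e^{4\sqrt t-\kappa t},$$
so $W_{t'}=W_t$. Hence $V_t=V$ is eventually constant. The function $\nu_V(y_t(s))$ is nondecreasing and tends to $0$ along the $K'$-times, so it vanishes. Thus $\Re y(s)\in V$, contrary to (A2).

\medskip
Take a large $t$ as in Claim 2, and apply Lemma \ref{passage} to $z=y_t(s)$ and $N=N_{V_t}$. For at least half of the $r\in[0,1]$ we get $\ell\le t/2$ such that $g_\ell u_rz\in K''$ and, by Claim 1,
$$\delta/(2R)\le\dist(g_\ell u_rz,W_t)\le2R\delta.$$
All other sheets are farther away. By (\ref{shadow}), $t+\ell$ is a $K_*$-time of $s+re^{-2t}$. So $E_T$ occupies at most half of $[s,s+e^{-2t}]$. Thus no point of $E_T$ is a density point, and $E_T$ is null.
\end{proof}

We now fix the data for the rest of the proof. Let $M_0$ be as in Lemma \ref{hodge}, let $f=f_{M_0}$, and let $K$ be given by Proposition \ref{avoid} for $M_0$. Removing a null set from $J_0$, we assume that every $s\in J_0$ returns frequently to $K$ with a fixed rate. By Theorem \ref{forni}(1), there is $\eta\in(0,1)$ such that for $s\in J_0$, all large $t$ and all $v$ balanced at $y(s)$,
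\begin{equation}\label{gap}
e^{-(1-\eta)t}\|v\|_{y(s)}\le\|v\|_{y_t(s)}\le e^{(1-\eta)t}\|v\|_{y(s)}.
\end{equation}
Here we compare the two norms at $K$-times, and use (N2) in the gaps between them. Let $R$ be given by Lemma \ref{passage} for the Hodge norms and the set $K$, and put $\kappa=\eta/(8R)$. Let $K_1\subset\cH$ be a compact set containing the $1$-neighbourhoods of $u_{[0,1]}K$ and of $\{f\le R\}$.

We will choose $\delta>0$ small in terms of these data, and then $\varepsilon>0$ small in terms of $\delta$. Implied constants below do not depend on $\delta$, $\varepsilon$ or $t$. Note that nonzero integral classes have norm $\gg1$ over $K_1$.

For each $s\in J_0$ such that $T_s$ is not weakly mixing, choose $\psi_s$ and $\theta_s\notin\Z$ as in Section 3. Given a Lipschitz function $\varphi$ and $T\in\N$, let $\cE=\cE(\varphi,T)$ be the set of these $s$ such that
\begin{enumerate}
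\item $\|\psi_s-\varphi\|_1<\varepsilon$;
\item at every $K_1$-time $t\geq T$ there is a class $w_t(s)\in\theta_s\iota+H^1(S;\Z)$ which is $\varepsilon$-tame at $y_t(s)$.
\end{enumerate}
The class $w_t(s)$ is unique because $\varepsilon$ is small. By Lemma \ref{veech} and the separability of $L^1$, countably many sets $\cE(\varphi,T)$ cover all the exceptional parameters. It is therefore enough to show that each has outer measure zero. Write $\cE=\cE^{\mathrm{small}}\cup\cE^{\mathrm{large}}$, where $s\in\cE^{\mathrm{large}}$ if
\begin{equation}\label{large}
\|\pi_{y(s)}w_t(s)\|_{y_t(s)}\geq e^{-\kappa t}
\end{equation}
for arbitrarily large $K$-times $t$, and $s\in\cE^{\mathrm{small}}$ otherwise.

\subsection{The small balanced part}
\begin{lemma}\label{nodecay}
Let $c:J\to H^1(S;\R)$ be $C^1$, with $c(s)$ balanced at $y(s)$. Then for almost every $s\in J_0$ with $c(s)\neq0$,
$$\beta(s):=\limsup_{t\to\infty}\frac1t\log\|c(s)\|_{y_t(s)}\geq0.$$
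\end{lemma}

\begin{proof}
Suppose not. By (\ref{gap}), there is $\beta_0\in[-1+\eta,0)$ such that $\{|\beta-\beta_0|<\xi\}$ has positive measure for every $\xi>0$. Fix $\xi<\min(|\beta_0|,\eta/(8R))$. For some $T'$, the set $E$ of $s\in J_0$ with $|\beta(s)-\beta_0|<\xi$ and
$$\|c(s)\|_{y_t(s)}\le e^{(\beta_0+\xi)t}\quad\text{for all }t\geq T'$$
has positive measure. Let $s\in E$. Since $s$ returns frequently to $K$, there are arbitrarily large $K$-times $t$ with $\|c(s)\|_{y_t(s)}\geq e^{(\beta_0-\xi)t}$.

Apply Lemma \ref{passage} at $z=y_t(s)$ to the Hodge norm of $c(s)$, with threshold $e^{3\xi t}|c(s)|_z$, and use (\ref{shadow}). For at least half of the $s'\in[s,s+e^{-2t}]$ we obtain $\ell\le\eta t/2$ with
$$\|c(s)\|_{y_{t+\ell}(s')}\gg e^{(\beta_0+2\xi)t}.$$
By (N2), the norm of $c(s')-c(s)$ on the same surface is $\ll e^{-2t}e^{t+\ell}\le e^{(\beta_0-\eta/2)t}$. So the same lower bound holds for $c(s')$. Since $\beta_0+\xi<0$, this shows that $s'\notin E$ when $t$ is large. Hence no point of $E$ is a density point, a contradiction.
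\end{proof}

Let $s\in\cE^{\mathrm{small}}$, and consider large $K$-times $t<t'\le t+2\sqrt t$. Apply Lemma \ref{track} to $w_t(s)$ with $\ell=t'-t$. Here $\Delta\ll e^{-\kappa t+4\sqrt t}$, so $\|w_t(s)\|_{y_{t'}(s)}\ll\varepsilon$. The integral class $w_{t'}(s)-w_t(s)$ must therefore vanish. Thus, at all large $K$-times, $w_t(s)$ equals a fixed class
$$w=\theta_s\iota-n,\qquad n\in H^1(S;\Z).$$
The number $\langle\Re y_t(s),w\rangle=e^t\langle\Re y(s),w\rangle$ is bounded along the $K$-times, so it is zero. As $\langle\Re y(s),\iota\rangle=\pm\sum a_j(s)\neq0$, we get
$$\pi_{y(s)}w=c_n(s):=\pi_{y(s)}\left(\frac{\langle\Re y(s),n\rangle}{\langle\Re y(s),\iota\rangle}\,\iota-n\right).$$
The norm of this class is less than $e^{-\kappa t}$ at all large $K$-times, so its exponent $\beta(s)$ is at most $-\kappa$. There are countably many functions $c_n$, each of class $C^1$. By Lemma \ref{nodecay}, $\pi_{y(s)}w=0$ unless $s$ lies in a fixed null set.

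If $\pi_{y(s)}w=0$, then $\theta_s\iota-n=q\Re y(s)$ in $H^1(S;\R)$ for some $q$. If $q\neq0$, then $\Re y(s)$ lies in the span of $\iota$ and $n$. This is a proper rational subspace, since the genus is at least two, and (A2) is violated. If $q=0$, then $\theta_s\in\Z$ because $\iota$ is primitive, which is also impossible. Hence $\cE^{\mathrm{small}}$ is null.

\subsection{The large balanced part}
Let $s\in\cE^{\mathrm{large}}$ and let $t$ be a large $K$-time satisfying (\ref{large}). Put
$$z=y_t(s),\qquad w=w_t(s),\qquad c=\pi_zw.$$
Then $e^{-\kappa t}\ll|c|_z\ll\varepsilon$, and in particular $|c|_z<\delta$. Apply Lemma \ref{passage} to the Hodge norm of $c$, with threshold $\delta$. Let $r$ be one of the resulting values and $\ell$ the corresponding time. By the choice of $\kappa$, we have $\ell+1\le\eta t/4$. Put $s'=s+re^{-2t}$, where we may assume $r>0$.

\medskip
\noindent\textbf{Claim.} \emph{The parameter $s'$ does not belong to $\cE$.}
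\medskip

Suppose that it does, and put $z'=y_t(s')$. By (\ref{shadow}), both $z'$ and $g_\ell z'$ lie in $K_1$. By Lemma \ref{holder} there is $\vartheta\equiv\theta_{s'}-\theta_s\pmod1$ with $|\vartheta|\ll\varepsilon e^{-t}$. Since $\|\iota\|_z\ll e^t$, the class
$$w'=w+\vartheta\iota\in\theta_{s'}\iota+H^1(S;\Z)$$
has norm $\ll\varepsilon$ at $z'$. Therefore $w'=w_t(s')$, and $w'$ is $\varepsilon$-tame at $z'$.

Let $c'=\pi_{z'}w'$. By (\ref{shadow}), $\pi_{z'}$ differs from $\pi_{u_rz}=\pi_z$ by $O(e^{-t})$. By (\ref{gap}), $\|\vartheta\pi_z\iota\|_z\ll e^{-\eta t}$. Hence $\|c'-c\|_{z'}\ll e^{-\eta t}$. For $0\le h\le\ell+1$, property (N2) now gives
$$\frac{\|c'-c\|_{g_hz'}}{\|c\|_{g_hz'}}\ll e^{-\eta t+\kappa t+2h}\le e^{-\eta t/4}.$$
So the norms of $c$ and $c'$ are comparable along this piece of trajectory. By (\ref{shadow}), (\ref{compare}) and Lemma \ref{passage}(3),
$$\int_0^{\ell+1}\frac{\|c'\|_{g_hz'}}{\sys(g_hz')}\,dh\ll\int_0^{\ell+1}|c|_{g_hu_rz}\,f(g_hu_rz)^D\,dh\le R\delta.$$
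As $\delta$ is small and $\varepsilon<\delta$, Lemma \ref{track} yields $\|w'\|_{g_\ell z'}\ll\delta$. On the other hand, the projection to the balanced part is bounded over $K_1$, so Lemma \ref{passage}(2) gives $\|w'\|_{g_\ell z'}\gg\|c'\|_{g_\ell z'}\gg\delta$. Thus
$$\delta\ll\|w'\|_{y_{t+\ell}(s')}\ll\delta.$$

Now $t+\ell$ is a $K_1$-time of $s'$, so $w_{t+\ell}(s')$ exists and has norm less than $\varepsilon$. The class $w'-w_{t+\ell}(s')$ is integral. If $\delta$ is small enough, the upper bound forces this class to be zero. If $\varepsilon$ is small enough in terms of $\delta$, the lower bound shows that it is not zero. This contradiction proves the claim.

\medskip
By the claim, $\cE$ has outer measure at most $e^{-2t}/2$ in $[s,s+e^{-2t}]$, for arbitrarily large $t$. This holds at every $s\in\cE^{\mathrm{large}}$. By the Lebesgue density theorem for outer measure, $\cE^{\mathrm{large}}$ is null. So $\cE$ is null, and Theorem \ref{thm:main} is proved. \qed

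\end{document}
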